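\documentclass[12pt,fleqn]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{definition}{Definition}[section]
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{corollary}[definition]{Corollary}
\theoremstyle{definition}
\newtheorem{remarks}[definition]{Remarks}
\newtheorem{example}[definition]{Example}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\kb}{\overline{k}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\spl}{\mathfrak{sl}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Hom}{\operatorname{Hom}}

\begin{document}
\title{Descent for Laplace transforms and solvability of differential equations by definite integrals}
\author{Claude}
\date{Autonomous unpublished manuscript}
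\maketitle

\begin{abstract}
Differential Galois theory decides whether a linear differential equation can be solved by quadratures or by equations of lower order. Most classical special functions, however, are given by definite integrals $\int e^fg_1^{\alpha_1}\cdots g_r^{\alpha_r}\omega$. We prove that a second order equation with an irregular singular point is solvable by such integrals, of any dimension, if and only if it has Liouvillian solutions or is, up to gauge transformation and twist, a pullback of the equation of ${}_1F_1$ or ${}_0F_1$. Thus the irregular analogue of Dwork's conjecture is true and the problem is decidable. Mathieu's equation and the quartic anharmonic oscillator are not solvable in this way, for any value of the spectral parameter. In any order $n$, an irreducible factor of a Gauss--Manin system of such integrals is either induced from an exponential twist of a Fuchsian equation, or is the Laplace transform of a Fuchsian equation of order less than $n$ and has reducible monodromy. The proof solves a descent problem with two obstructions. One vanishes by the $C_1$-property and the other by Hodge theory.
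\end{abstract}

\section{Introduction}

Throughout, $k=\C(x)$ with $\partial=\frac{d}{dx}$, and $\kb$ is an algebraic closure of $k$. We study the following question about an operator $L\in k[\partial]$.

\medskip\noindent
{\it Can the solutions of $L$ be expressed by definite integrals}
\begin{equation}\label{int}
y(x)=\int_{\gamma_x}e^{f}g_1^{\alpha_1}\cdots g_r^{\alpha_r}\,\omega ,
\end{equation}
{\it where $f$, the $g_i$ and the form $\omega$ are algebraic in $x$ and in any number of integration variables, and the $\alpha_i$ are complex numbers?}

\medskip
There are algorithms for solving $L$ by quadratures \cite{Ko,vdP-S} and by equations of lower order \cite{Si,N-vdP}. Using a decomposition theorem of Katz \cite{Ka1} and descent over $C_1$-fields, Compoint, van der Put and Weil \cite{C-vdP-W} write a suitable irreducible $L$ as a tensor product of an absolutely irreducible operator and an operator with algebraic solutions. These reductions stop at operators with a simple Galois group. One then looks for solutions in terms of particular special functions, for instance with \cite{D-H-K,H-Y}. A failure of that search leaves open the possibility of some other integral formula. The Galois group does not settle this, since Bessel's equation and Mathieu's equation both have group ${\rm SL}_2$. Mathieu functions have long been believed to have no representation by integrals of simpler functions (see \cite{Ar}).

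We first make the question precise. A {\it datum} consists of a smooth complex variety $Y$, two morphisms $\pi,f:Y\to\A^1$, invertible functions $g_1,\dots,g_r$ on $Y$, and $\alpha\in\C^r$. Put $R_\alpha=(\mathcal{O}_Y,\,d+\sum\alpha_i\,dg_i/g_i)$. The {\it Gauss--Manin modules} of the datum are the differential modules $k\otimes H^j\pi_+(R_\alpha\otimes e^f)$, that is, the twisted de Rham cohomology groups of the generic fibre of $\pi$.

\begin{definition}{\rm
A differential module over $k$ is {\it of Euler--Laplace type} if each of its composition factors occurs in a Gauss--Manin module. An operator is {\it solvable by Euler--Laplace integrals} if it has a non-zero solution in a Liouvillian extension of the Picard--Vessiot field of a module of Euler--Laplace type.}
\end{definition}

Integration over compact or rapid decay cycles defines solutions of the Gauss--Manin modules (cf.\ \cite{H-R}). So the definition covers everything obtained from the integrals (\ref{int}) by algebraic operations, differentiation, quadratures and exponentials of quadratures. Factors $\log g_i$ in the integrand, and chains with boundary on a subvariety, only produce extensions of such modules and are covered too.

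\begin{theorem}\label{two}
Suppose that $y''=ry$, with $r\in k$, has an irregular singular point. This equation is solvable by Euler--Laplace integrals if and only if it has a non-zero Liouvillian solution, or its solutions are
\[ y=\exp\Big(\int\rho\Big)\cdot\big(r_0F(\psi)+r_1F'(\psi)\big), \]
where $\rho,r_0,r_1,\psi\in k$ and $F$ runs through the solutions of one of the equations
\begin{equation}\label{hyp}
zF''+(b-z)F'-aF=0,\qquad zF''+bF'-F=0\qquad(a,b\in\C).
\end{equation}
For $r\in\Qb(x)$ the condition is decidable.
\end{theorem}

The solutions in this theorem are those sought in \cite{D-H-K,H-Y}. So Kovacic's algorithm and the search for Bessel and Whittaker solutions together miss no irregular second order equation that is solvable by integrals. For arbitrary order we prove the following.

\begin{theorem}\label{all}
Let $M$ be an irreducible module of Euler--Laplace type, of dimension $n$. Then one of the following holds.

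\noindent{\rm (i)} $M$ is obtained by restriction of scalars from $e^c\otimes R$, where $c$ lies in a finite extension $k'$ of $k$ and $R$ is a regular singular module over $k'$.

\noindent{\rm (ii)} $M$ is the cokernel of $\partial_s+1$ on $k\otimes_{\C[x]}N$, for a simple regular holonomic module $N$ on the $(x,s)$-plane whose generic rank lies between $1$ and $n-1$. Moreover, the monodromy group of $M$ commutes with a non-scalar matrix.
\end{theorem}

In case (ii), the many integrations in (\ref{int}) are replaced by a single one, $\int e^s\Phi(x,s)\,ds$, where $\Phi$ satisfies a Fuchsian equation in $s$ of order less than $n$. Here and below, monodromy means the ordinary topological monodromy.

\begin{corollary}\label{dense}
Let $L$ have order $n\geq2$ and module $M$. If $\End(M)$ is irregular and the monodromy group is Zariski dense in ${\rm PGL}_n$, then $L$ is not solvable by Euler--Laplace integrals.
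\end{corollary}

Dwork conjectured that a globally nilpotent second order equation which is not solvable by quadratures is an algebraic pullback of Gauss' equation. Krammer \cite{Kr} gave a counterexample of geometric origin, and infinitely many are now known \cite{F-L-Q}. So the irregular singular point in Theorem \ref{two} is essential. The closest positive result known to us is Gorelov's theorem \cite{Go} that $E$-functions of order two are expressed by confluent hypergeometric functions; Fres\'an and Jossen \cite{F-J} showed that this fails in order three. Gorelov's hypothesis is arithmetic, and it forces slope one at $\infty$ and apparent singularities outside $\{0,\infty\}$. Theorem \ref{two} allows arbitrary singular points, slopes and exponents.

The method is to replace $f$ by $tf$. This standard device (see \cite{Ka2,K-S,F-J}, and \cite{Sa,Mo} for its role in irregular Hodge theory) turns a Gauss--Manin module into a connection in $(x,t)$ which is very simple in the variable $t$. An irreducible factor $M$ at $t=1$ deforms with $t$, but a priori only over a finite extension of $\C(t)$. We prove that the deformation descends to $\C(t)$. As in \cite{Ka1,C-vdP-W} there is an obstruction in a Brauer group, which vanishes because $\C(t)$ is a $C_1$-field. The main point is a second obstruction, a possible induction from $t^{1/m}$. We exclude it for rational $\alpha$ by the Hodge theoretic form of the fact that a Gauss sum is not a power of $p$; the shift of Hodge numbers under Kummer convolution is computed in general in \cite{D-S}. We pass to complex $\alpha$ by an argument going back to Simpson \cite{Sim} and developed in \cite{B-W}. In order two, the structure theorem of \cite{L-P-T} would show that the deformation is pulled back from some curve. It is the descent that identifies the equation on that curve.

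We do not classify Fuchsian equations, and in order at least three we obtain necessary conditions only.

We write $e^c$ and $t^\beta$ for the modules of rank one generated by these functions, and $\spl(M)$ for the endomorphisms of $M$ of trace zero. Modules of Euler--Laplace type are stable under subquotients, extensions and, by the K\"unneth formula, tensor products. They include all modules of dimension one (take $Y$ open in the line). So they are stable under duals, because $M^*=\bigwedge^{n-1}M\otimes(\det M)^{-1}$. Hence a module which becomes trivial over the Picard--Vessiot field of a module of Euler--Laplace type is itself of that type.

\section{A version of Katz' decomposition for Laplace transforms}

\subsection{The category of Laplace transforms}

Put $S=k[t,t^{-1}]$. A {\it connection} is a finitely generated $S$-module $V$ with commuting actions of $\partial$ and $\partial_t$. It is free over $S$, and connections form a neutral Tannakian category over $\C$. The fibre $V_1:=V/(t-1)V$ is a differential module over $k$. A morphism is zero, or bijective, if it is so at $t=1$.

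Let $K$ be an algebraically closed field of characteristic zero. A $\partial_t$-module, free of finite rank over $K[t,t^{-1}]$, is {\it of exponential type} if it is regular singular at $t=0$ and its exponential factors at $\infty$ have the form $e^{ct}$ with $c\in K$. The Laplace transform of a $K[s,\partial_s]$-module is the same space with $t=-\partial_s$ and $\partial_t=s$. We use two classical facts (\cite{Ma}, and \cite{Ka2}, \S2.10 and Chapter 12).

\medskip\noindent
(L1) After inverting $t$, the transforms of the regular holonomic modules are exactly the modules of exponential type.

\smallskip\noindent
(L2) Let $N$ be regular holonomic, and suppose that its transform has no non-zero submodule or quotient supported at $t=0$. Then the generic rank of $N$ is the rank of the transform minus the dimension of its space of horizontal sections over $K((t))$.

\medskip
For a regular holonomic algebraic $\mathcal{D}$-module $N$ on the $(x,s)$-plane put $\widehat N=S\otimes_{\C[x,t]}N$, again with $t=-\partial_s$ and $\partial_t=s$. This is an exact functor. By (L1), $\widehat N$ is a connection, of exponential type over $\kb$. Let $\F$ be the full subcategory of the connections isomorphic to some $\widehat N$.

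\begin{lemma}\label{cat}
{\rm (1)} $\F$ is stable under subquotients, tensor products and duals. It contains $S\otimes P$ for every $P$ of exponential type over $\C[t,t^{-1}]$.

\noindent{\rm (2)} If $N$ is simple and $\widehat N\neq0$, then $\widehat N$ is simple and determines $N$.

\noindent{\rm (3)} For a datum put $h=(\pi,f):Y\to\A^2$. Its Gauss--Manin modules are the fibres at $t=1$ of the transforms of the modules $H^jh_+R_\alpha$. In particular, every module of dimension one over $k$ is the fibre of an object of $\F$.
\end{lemma}
\begin{proof}
A subconnection of $\widehat N$ is the transform of its preimage in $N$. This gives the statement on subquotients, and also (2), since a simple $N$ is the socle of $\widehat N$ over the Weyl algebra. The Laplace transform turns convolution in $s$ into the tensor product, and commutes with duality up to $s\mapsto-s$. These operations preserve regular holonomicity. The last assertion of (1) follows from (L1).

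For (3), factor $\pi$ through $h$. The direct image of $N\otimes e^s$ on the $x$-line is the complex $\partial_s+1:N\to N$, and $\partial_s+1=1-t$. Inverting $t$ does not change its cohomology, and $1-t$ is injective on the free module $\widehat N$.
\end{proof}

Write $V^\partial$ for the kernel of $\partial$ on $V$. It is a module over $\C[t,t^{-1}]$ with an action of $\partial_t$, and $S\otimes V^\partial$ is a subconnection of $V$.

\begin{lemma}\label{fibre}
Let $V\in\F$. Then $V^\partial$ is of exponential type, and the natural map $V^\partial/(t-1)V^\partial\to(V_1)^\partial$ is bijective. If $V$ is simple, then $V_1$ is semisimple.
\end{lemma}
\begin{proof}
Write $V=\widehat N$. For a suitable non-zero $d\in\C[x]$, the module $V'=N[d^{-1},t^{-1}]$ is free of finite rank over $\C[x,d^{-1},t,t^{-1}]$. Horizontal elements of $V$ or $V_1$ have no poles where $d\neq0$, so they lie in $V'$ or $V'/(t-1)V'$. The kernel and cokernel of $\partial$ on $N[d^{-1}]$ are regular holonomic on the $s$-line, being the cohomology of a direct image. By (L1), the kernel and cokernel of $\partial$ on $V'$ are of exponential type. In particular the cokernel has no $(t-1)$-torsion. The snake lemma for multiplication by $t-1$ gives the bijection.

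Let $V$ be simple and let $A\subset V_1$ be a submodule of dimension $a>0$. Choose $\mathcal{L}\in\F$ with $\mathcal{L}_1\cong\bigwedge^aA$. The object $W=\mathcal{L}^{-1}\otimes\bigwedge^aV$ is semisimple, so $S\otimes W^\partial$ is a direct summand of it. Therefore the maximal trivial submodule of $W_1$ is a direct summand of $W_1$. It contains the line $\mathcal{L}_1^{-1}\otimes\bigwedge^aA$, so there is a retraction $p:\bigwedge^aV_1\to\bigwedge^aA$. Then $v\mapsto p(v\wedge\,\cdot\,)$ is a retraction of $V_1$ onto $\Hom(\bigwedge^{a-1}A,\bigwedge^aA)=A$.
\end{proof}

\begin{proposition}\label{katz}
Let $V\in\F$ be simple and let $m$ be the number of isotypical components of $V_1$. Then $V\otimes t^{1/m}\cong V$. If $m=1$, then $V\cong\mathcal{M}\otimes P$, where $P$ is of exponential type over $\C[t,t^{-1}]$, $\mathcal{M}\in\F$, and $\mathcal{M}_1$ is irreducible.
\end{proposition}
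\begin{proof}
Consider the algebra $B=\End(V)^\partial$ over $\C[t,t^{-1}]$, with its derivation $\partial_t$. By Lemma \ref{fibre}, its fibre at $t=1$ is the semisimple algebra $\End_\partial(V_1)$, whose center has dimension $m$. Parallel transport identifies all fibres of $B$ as algebras. So the center $Z$ of $B$ is finite \'etale of degree $m$, and $B$ is an Azumaya algebra over $Z$.

An idempotent of $Z$ is killed by $\partial_t$, so it is an endomorphism of the simple object $V$. Hence $Z$ is connected, and $Z=\C[u,u^{-1}]$ with $u^m=t$. The automorphism $u$ of the $S$-module $V$ commutes with $\partial$ and satisfies $[\partial_t,u]=u/(mt)$. It is an isomorphism $V\otimes t^{1/m}\to V$.

Suppose $m=1$. Since $\C(t)$ is a $C_1$-field, $B=\End(P)$ for a free $\C[t,t^{-1}]$-module $P$. Derivations of a matrix algebra are inner, so the derivation of $B$ comes from an action of $\partial_t$ on $P$ with trivial determinant. At $0$ and at $\infty$, the differences of the exponential parts of $P$ are exponential parts of $B$, and their sum is zero. So $P$ is of exponential type. Now $\mathcal{M}=\Hom_B(P,V)$ is a subconnection of $P^*\otimes V$, hence lies in $\F$, and $V\cong\mathcal{M}\otimes P$. Finally $\End_\partial(\mathcal{M}_1)=\C$, so the semisimple module $\mathcal{M}_1$ is irreducible.
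\end{proof}

\subsection{The Kummer obstruction}

\begin{proposition}\label{kummer}
For any datum, let $N$ be a composition factor of some $H^jh_+R_\alpha$ with $\widehat N\neq0$. Then $\widehat N\otimes t^{1/m}\not\cong\widehat N$ for all $m\geq2$.
\end{proposition}
\begin{proof}
We identify regular holonomic modules with perverse sheaves. Call a simple $N$ {\it negligible} if $\widehat N=0$. This means that $N$ is supported on a line $x={\rm const}$, or is pulled back from the $x$-line. For a root of unity $\chi\neq1$, let $\mathcal{L}_\chi$ be the local system on $\Gm$ with monodromy $\chi$, and let $K_\chi$ be the extension by zero of $\mathcal{L}_\chi[1]$ to $\A^1$. Write $N*K_\chi$ for the additive convolution in $s$ with compact supports. Its transform is $\widehat N\otimes t^\beta$, placed in degree zero, where $\exp(2\pi i\beta)=\chi^{\pm1}$. So if $N$ is simple and not negligible, the perverse cohomology sheaves of $N*K_\chi$ have together exactly one non-negligible composition factor. Call $N$ {\it $\chi$-periodic} if this factor is $N$. By Lemma \ref{cat}(2), this is equivalent to $\widehat N\otimes t^\beta\cong\widehat N$.

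Call $\alpha\in\C^r$ {\it bad} if, for some datum with exponent vector $\alpha$ and some $\chi$, one of the $H^jh_+R_\alpha$ has a $\chi$-periodic composition factor. We have to show that no vector is bad. Put ${\bf e}(\alpha)=(\exp2\pi i\alpha_1,\dots,\exp2\pi i\alpha_r)$.

\medskip\noindent
{\it Step 1. A rational vector is not bad.}
We use complex mixed Hodge modules, that is, real mixed Hodge modules \cite{Sai} with an endomorphism of square $-1$ (as in \cite{P-P-S}). Let $\C^{p,q}$ be the complex Hodge structure of dimension one and type $(p,q)$. A simple complex Hodge module has a simple underlying perverse sheaf. Two simple ones with the same underlying sheaf differ by tensoring with a unique $\C^{p,q}$. These facts follow from Saito's structure theorem and \cite{De}, Proposition 1.13.

For rational $\alpha$ the module $R_\alpha$ has finite monodromy and carries a variation of type $(0,0)$. The same holds for $\mathcal{L}_\chi$. So a $\chi$-periodic factor $N$ underlies a simple Hodge module $\mathcal{N}$. Let $G$ be the Grothendieck group of complex mixed Hodge modules on $\A^2$, modulo the negligible simple objects. The classes $[\mathcal{N}\otimes\C^{p,q}]$ are linearly independent in $G$. The Grothendieck ring of Hodge modules on $\A^1$ acts on $G$ by convolution, and the constant sheaf $\C_{\A^1}$ acts as zero. Periodicity gives $[\mathcal{N}]*[K_\chi]=[\mathcal{N}\otimes\C^{a,b}]$ for some integers $a,b$. If $m\geq2$ is the order of $\chi$, it follows that
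\begin{equation}\label{power}
[\mathcal{N}]*[K_\chi]^{*m}=[\mathcal{N}\otimes\C^{ma,mb}].
\end{equation}

We now compute $[K_\chi]^{*m}$. Up to the sign $(-1)^m$, it is the class of the direct image with compact supports of $\mathcal{L}_\chi(s_1\cdots s_m)$ under $\Sigma=s_1+\dots+s_m:\Gm^m\to\A^1$. Since $\chi^m=1$, this local system is pulled back from a non-trivial local system $\mathcal{L}'$ of rank one on the torus $T=\Gm^m/\Gm$. Let $T_0\subset T$ be given by $\Sigma=0$, let $T_1$ be its complement, and put $h_i=[R\Gamma_c(T_i,\mathcal{L}')]$. As $\mathcal{L}'$ has no cohomology on $T$, we have $h_0+h_1=0$. Moreover $\Sigma^{-1}(\Gm)\cong T_1\times\Gm$ and $\Sigma^{-1}(0)\cong T_0\times\Gm$. Write $\mathbb{L}=[\C^{1,1}]$ and let $\delta$ be the constant sheaf on the origin. Then
\[ (-1)^m[K_\chi]^{*m}=h_1\big([\C_{\A^1}]-[\delta]\big)+h_0(\mathbb{L}-1)[\delta]=h_1[\C_{\A^1}]+\mathbb{L}h_0[\delta]. \]
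The class $h_0$ comes from the cohomology with compact supports of a finite cover of $T_0$, which has dimension $m-2$. So all its Hodge types $(p,q)$ satisfy $0\leq p\leq m-2$. The left side of (\ref{power}) is therefore a linear combination of classes $[\mathcal{N}\otimes\C^{p,q}]$ with $1\leq p\leq m-1$. This is impossible, since $m$ divides $ma$.

\medskip\noindent
{\it Step 2. Suppose that the Zariski closure $W$ of ${\bf e}(\alpha)$ over $\Qb$ is a translate of a subtorus by a torsion point. Then $\alpha$ is not bad.}
Suppose it is. Badness is witnessed by finitely many constructible complexes and morphisms: the direct image under $h$, the convolution $N*K_\chi$, their perverse truncations and their composition series. On a finite triangulation these are given by finitely many matrices. So they are defined over a finitely generated subalgebra $\Gamma\subset\C$ containing $\Qb[W]$.

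After inverting an element of $\Gamma$, we may assume that the cohomology modules of all stalks and costalks along the finitely many strata are free, and that all constructions commute with every specialization $\Gamma\to\C$. The support conditions defining perverse sheaves and intersection complexes then persist under specialization. After inverting one more element, so does the irreducibility of the local systems involved (by Burnside's theorem), and so does the non-triviality of any given monodromy operator. Thus composition series specialize to composition series, with the same negligible terms, and $N$ specializes to a $\chi$-periodic sheaf.

The image of ${\rm Spec}\,\Gamma\to W$ contains a dense open set, hence a torsion point. So some rational vector is bad, contradicting Step 1.

\medskip\noindent
{\it Step 3. No vector is bad.}
Let $\sigma\in{\rm Aut}(\C/\Qb)$ and let $\alpha$ be bad. Conjugating the datum and the $\mathcal{D}$-modules by $\sigma$ shows that $\sigma(\alpha)$ is bad. Conjugating the coefficients of the sheaves instead shows that every $\beta$ with ${\bf e}(\beta)=\sigma({\bf e}(\alpha))$ is bad.

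Suppose that bad vectors exist in $\C^r$. Let $d$ be the largest transcendence degree of a vector $\alpha$ or ${\bf e}(\alpha)$ with $\alpha$ bad. It is attained by a bad vector itself. Indeed, if ${\bf e}(\alpha)$ has transcendence degree $d$, then the logarithms of its conjugates are bad, and by Baire's theorem they do not all lie on the countably many $\Qb$-varieties of dimension less than $d$.

So let $X\subset\C^r$ be an irreducible $\Qb$-variety of dimension $d$ whose generic points are bad. The image under ${\bf e}$ of each generic point lies on a $\Qb$-variety of dimension at most $d$. By Baire's theorem again, ${\bf e}(X)$ lies in one irreducible $\Qb$-variety $W$ of dimension $d$, and it is Zariski dense there. By Ax's theorem \cite{Ax}, the Zariski closure of the exponential of an irreducible variety is a coset of a subtorus. Hence $W$ is such a coset, and for dimension reasons $X$ is a component of ${\bf e}^{-1}(W)$.

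If an integral linear form is constant on $X$ with value $\lambda$, then $\lambda$ and $\exp(2\pi i\lambda)$ are both algebraic. By the Gelfond--Schneider theorem, $\lambda\in\Q$. Thus $W$ is a torsion translate of a subtorus. Choose a generic point $\alpha$ of $X$ such that ${\bf e}(\alpha)$ is generic in $W$. It is bad, contradicting Step 2.
\end{proof}

\begin{theorem}\label{descent}
Every irreducible module $M$ of Euler--Laplace type is isomorphic to $\mathcal{M}_1$ for a simple object $\mathcal{M}$ of $\F$.
\end{theorem}
\begin{proof}
By Lemma \ref{cat}, $M$ is a composition factor of $V_1$, where $V=\widehat N$ and $N$ is a composition factor of some $H^jh_+R_\alpha$. Propositions \ref{katz} and \ref{kummer} give $m=1$ and $V\cong\mathcal{M}\otimes P$. So $V_1$ is a sum of copies of the irreducible module $\mathcal{M}_1$. Thus $\mathcal{M}_1\cong M$, and $\mathcal{M}$ is simple.
\end{proof}

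\section{Solving by integrals}

We begin with a remark on local exponents. Let $E$ be a module of exponential type over $\kb[t,t^{-1}]$, with a commuting action of $\partial$, and put $\theta=t\partial_t$. The generalized eigenspaces of $\theta$ on $E\otimes\kb((t))$ have finite dimension over $\kb$. They are stable under $\partial$, because $(\theta-\lambda)^jv=0$ implies $(\theta-\lambda)^{j+1}\partial v=0$. So $\theta$ is an endomorphism of each of these differential modules, and its eigenvalues are constants. The same argument applies at $\infty$, after splitting off each factor $e^{ct}$. Thus {\it all exponents of $E$ with respect to $t$ lie in $\C$}.

\subsection{The general case}

An object $V$ of $\F$ is a flat bundle on $U\times\Gm$ for some Zariski open subset $U$ of the line. Let $T$ be its monodromy along $\{x_0\}\times\Gm$. It commutes with the monodromy of $V_1$.

\begin{lemma}\label{rank}
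Let $V=\widehat N\neq0$ with $N$ simple. The generic rank of $N$ is the rank of $T-1$. If $T=1$, then $V_1$ has the form {\rm (i)} of Theorem \ref{all}.
\end{lemma}
\begin{proof}
The module $N_k=k\otimes_{\C[x]}N$ is simple over $k[t,\partial_t,\partial]$ and is not $t$-torsion. Its $t$-torsion submodule is stable under $\partial$, hence zero. Let $N'$ be the smallest $k[t,\partial_t]$-submodule with a $t$-torsion quotient. The map $N'\to N_k/N'$ induced by $\partial$ is $k[t,\partial_t]$-linear, so it is zero by the minimality of $N'$. Hence $N'=N_k$, and (L2) applies.

Choose a basis of $V$ near $t=0$ in which $\theta$ has no pole and no two eigenvalues of the residue differ by a non-zero integer. These eigenvalues are constants, so the Jordan form of the residue is unchanged by substituting a general $x_0$ for $x$. Therefore the horizontal sections over $\kb((t))$ form a space of dimension $\dim\ker(T-1)$. This proves the first claim.

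If $T=1$, then $N$ is supported on an irreducible curve which dominates the $x$-line. Let $k'$ be its function field and $c\in k'$ the restriction of $s$. By Kashiwara's equivalence, $N$ is generically the direct image of a regular singular module $R$ over $k'$. Then $V_1$ is the restriction of scalars of $e^c\otimes R$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{all}]
Take $\mathcal{M}$ as in Theorem \ref{descent}. Tensoring with $t^\beta$, $\beta\in\C$, does not change $\mathcal{M}_1$, so we may assume that $1$ is an eigenvalue of $T$. Write $\mathcal{M}=\widehat N$ with $N$ simple. If $T=1$, Lemma \ref{rank} gives (i). Otherwise $T$ is not scalar and the rank of $T-1$ lies between $1$ and $n-1$, which gives (ii).
\end{proof}

Suppose that a module $A$ of the form (i) is absolutely irreducible and has trivial determinant. Then $k'=k$, and $c$ is constant because $\det A$ is regular singular. So {\it such an $A$ is regular singular}.

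\begin{proof}[Proof of Corollary \ref{dense}]
The Galois group of $M$ contains ${\rm SL}_n$. Let $\Omega$ be the Picard--Vessiot field of a module of Euler--Laplace type, and suppose that $L$ has a non-zero solution which is Liouvillian over $\Omega$. The Galois group of $M$ over $\Omega$ is normal in the group over $k$, and it cannot contain ${\rm SL}_n$. So it consists of scalars. Hence $\spl(M)$ is trivial over $\Omega$ and is of Euler--Laplace type. This module is absolutely irreducible, irregular and of trivial determinant, and its monodromy is irreducible. Both cases of Theorem \ref{all} are excluded.
\end{proof}

\subsection{The special case of order two}

We use the following theorem of Katz (\cite{Ka2}, Theorem 3.7.1). An irreducible connection on $\Gm$, over an algebraically closed field of characteristic zero, which is regular at $0$ and has irregularity $1$ at $\infty$, is hypergeometric. In rank two, with coordinate $z$ and $\theta=z\frac{d}{dz}$, it is thus given by
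\[ (\theta-a_1)(\theta-a_2)-\lambda z(\theta-a_3)\quad\mbox{or}\quad(\theta-a_1)(\theta-a_2)-\lambda z . \]
Up to a twist by $z^{a_1}$ and a scaling of $z$, these are the equations (\ref{hyp}).

\begin{proof}[Proof of the equivalence in Theorem \ref{two}]
The equations (\ref{hyp}) are either reducible or solved by the integrals of $e^{zu}u^{a-1}(1-u)^{b-a-1}du$ and $e^{u+z/u}u^{-b}du$. Substituting $z=\psi(x)$ shows that the condition is sufficient.

Conversely, let $M$ be the module of an equation which is solvable by Euler--Laplace integrals and has no Liouvillian solutions. Its Galois group is ${\rm SL}_2$. As in the proof of Corollary \ref{dense}, the module $A=\spl(M)$ is of Euler--Laplace type. It is irregular and absolutely irreducible.

\medskip\noindent
{\it Extension of the bracket.}
By Theorem \ref{descent}, $A=\mathcal{A}'_1$ for some $\mathcal{A}'\in\F$. The bracket spans $\Hom_\partial(\bigwedge^2A,A)$. So $Q=\Hom(\bigwedge^2\mathcal{A}',\mathcal{A}')^\partial$ has rank one, by Lemma \ref{fibre}. Put $\mathcal{A}=\mathcal{A}'\otimes Q\in\F$. Then $\mathcal{A}_1\cong A$, and $\Hom(\bigwedge^2\mathcal{A},\mathcal{A})^\partial=Q\otimes Q^{-1}$ is trivial. Hence the bracket extends to a morphism of connections $\bigwedge^2\mathcal{A}\to\mathcal{A}$. The Jacobi identity and the non-degeneracy of the Killing form hold at $t=1$, and therefore everywhere. So $\mathcal{A}$ is a form of $\spl_2$ over $S$.

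Since $\kb(t)$ is a $C_1$-field, $\kb\otimes_k\mathcal{A}=\spl(E)$ for a free module $E$ of rank two over $\kb[t,t^{-1}]$. The two derivations come from commuting derivations of $E$ with trivial determinant. As in Proposition \ref{katz}, $E$ is of exponential type. Its exponential factors are $e^{\pm ct}$ for some $c\in\kb$. The fibre $E_1$ is irreducible, because $\spl(E_1)=\kb\otimes A$ is.

\medskip\noindent
{\it One has $c\neq0$.}
Otherwise $E$ is regular singular in $t$ at $0$ and $\infty$. Then $E=E_0\otimes_{\kb}\kb[t,t^{-1}]$, where $E_0$ is the sum of the generalized eigenspaces of $\theta$ for a set of representatives of the exponents modulo $\Z$. The space $E_0$ is stable under $\partial$ and isomorphic to $E_1$. By Schur's lemma, $\theta$ is scalar on $E_0$. So $\mathcal{A}$ has $T=1$, and $A$ has the form (i) by Lemma \ref{rank}. Then $A$ is regular singular, a contradiction.

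\medskip\noindent
{\it $E$ is irreducible as a $\partial_t$-module.}
Let $E'$ be a $\partial_t$-submodule of rank one. Then $\partial$ induces a morphism of $\partial_t$-modules $E'\to E/E'$. These two modules have different exponential factors, so the morphism is zero. Hence $E'_1$ is a submodule of $E_1$, which is impossible.

\medskip\noindent
{\it Identification over $\kb$.}
Put $\varphi=2c$ and $z=\varphi t$. Use the commuting derivations $\partial_z=\varphi^{-1}\partial_t$ and $\widetilde\partial=\partial-(\varphi'/\varphi)\,t\partial_t$; the second one kills $z$. The $\partial_z$-module $E\otimes e^{z/2}$ has exponential factors $1$ and $e^z$. By Katz' theorem it is hypergeometric of the first kind above. Its parameters $a_i$ are exponents, so they lie in $\C$, and $\lambda$ is fixed by the factor $e^z$. Therefore $E\otimes e^{z/2}\cong\kb\otimes_\C H$ as $\partial_z$-modules, where $H$ is a twist of Kummer's module over $\C[z,z^{-1}]$.

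The actions of $\widetilde\partial$ on the two sides differ by an endomorphism of an irreducible $\partial_z$-module, that is, by a scalar. So $\kb\otimes\mathcal{A}\cong\kb\otimes_\C\spl(H)$, compatibly with the bracket and with both derivations. Setting $t=1$ gives
\[ \kb\otimes A\cong\varphi^*\spl(H). \]
In particular $\varphi$ is not constant and $\spl(H)$ is absolutely irreducible.

\medskip\noindent
{\it Descent to $k$.}
The exponential factors $1,e^{\pm\varphi t}$ of $\mathcal{A}$ are permuted by $Gal(\kb/k)$, so $\varphi^2\in k$. If $\varphi\in k$, put $\psi=\varphi$. Otherwise some element of $Gal(\kb/k)$ sends $z$ to $-z$. It shows that the Lie algebra with connection $\spl(H)$ is isomorphic to its pullback under $z\mapsto-z$, over $\kb$ and hence over $\C$. By Schur's lemma $\spl(H)$ has no non-trivial automorphism preserving the bracket. So the isomorphism is a descent datum, and $\spl(H)$ descends to the coordinate $w=z^2$.

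By the $C_1$-property of $\C(w)$, the descended object is $\spl(H')$ for a connection $H'$ of rank two on $\Gm$ with trivial determinant. It is irreducible, regular at $0$, and has exponential factors $e^{\pm\sqrt w/2}$. By Katz' theorem it is hypergeometric of the second kind. In this case we replace $H$ by the corresponding second equation (\ref{hyp}), and take for $\psi$ the appropriate constant multiple of $\varphi^2$.

In both cases $\psi\in k$, and $\spl(M)$ and $\spl(\psi^*H)$ are isomorphic over $\kb$ as Lie algebras with connection. The isomorphism is unique, so it is defined over $k$. By the Skolem--Noether theorem it comes from a $k$-linear bijection $M\to\psi^*H$, under which the two derivations differ by an element of $k$. Thus $M\cong D\otimes\psi^*H$ with $\dim D=1$, which is the required form of the solutions.
\end{proof}

\subsubsection{A decision procedure}

Let $r\in\Qb(x)$. Kovacic's algorithm \cite{Ko} detects Liouvillian solutions. If there are none, we must decide whether $M\cong D\otimes\psi^*H$, with $H$ an irreducible equation (\ref{hyp}). Practical methods are given in \cite{D-H-K,H-Y}. The following slow one completes the proof of Theorem \ref{two}.

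\medskip\noindent
(1) A pole of $\psi$ of order $e$ is a singular point of $M$ of slope $e$ or $e/2$. So $\deg\psi$ is at most twice the sum of the slopes of $M$.

\smallskip\noindent
(2) At a zero of $\psi$ of order $e$, the exponent difference of $M$ is $\pm eb$ modulo $\Z$. For Kummer's equation, the difference of the formal exponents at a pole of order $e$ is $\pm e(2a-b)$ modulo $\Z$. An irreducible $H$ depends only on its parameters modulo $\Z$. So $H$ belongs to a finite list that can be computed.

\smallskip\noindent
(3) Let $u''=r_\psi u$ be the normal form of $\psi^*H$. The required equivalence has the form $u=py+qy'$ with $p^2,pq,q^2\in k$. For corresponding bases of solutions, with $y_1,y_2$ of Wronskian $1$,
\begin{equation}\label{pq}
p=u_1y_2'-u_2y_1',\qquad q=u_2y_1-u_1y_2 .
\end{equation}
Evaluate these expressions on formal solutions at any point; the exponential factors cancel. By (1) and (2), the number of singular points and the size of all exponents have computable bounds, independent of $\psi$. Hence so do the degrees of $p^2$, $pq$ and $q^2$.

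\smallskip\noindent
(4) The existence of $\psi,p,q$ is now equivalent to the solvability of finitely many systems of polynomial equations and inequations over $\Qb$ in their coefficients. This is decided by elimination.

\section{Appendix}

We apply Theorem \ref{two} to two classical families, and then show that the geometric hypothesis in Proposition \ref{kummer} cannot be dropped.

\begin{example}
{\it For all $\lambda\in\C$ and $\mu\in\C^*$, Mathieu's equation $\frac{d^2y}{d\zeta^2}+(\lambda-2\mu\cos2\zeta)y=0$ is not solvable by Euler--Laplace integrals in the variable $x=e^{2i\zeta}$.}

The equation reads $4(x\partial)^2y=(\lambda-\mu x-\mu/x)y$. Its only singular points are $0$ and $\infty$, and both have slope $1/2$. The formal Galois group at either point is the normalizer of a maximal torus of ${\rm SL}_2$. So the global group is this normalizer or ${\rm SL}_2$.

In the first case, the product $v$ of two eigenvectors of the torus satisfies $v^2\in k$, and $v^2$ has no poles on $\Gm$. The formal solutions give $v^2=O(x^{-1})$ at $\infty$ and $v^2=O(x)$ at $0$. This forces $v=0$, which is absurd. So there are no Liouvillian solutions.

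Suppose that $M\cong D\otimes\psi^*H$. Because of the slopes, $H$ is the equation of ${}_0F_1$, and $\psi$ has exactly two poles, simple ones at $0$ and $\infty$. So $\psi$ has a zero of order $1$ or $2$ at an ordinary point of $M$. Hence the square of the monodromy of $H$ at $0$ is scalar, and $2b\in\Z$. For $b\in\Z$ this monodromy is unipotent and non-trivial. For $b\in\frac12+\Z$ the solutions of $H$ are elementary. Both cases are impossible.
\end{example}

\begin{example}\label{poly}
{\it Let $P\in\C[x]$ have degree $d\geq1$, and suppose that $\sqrt P\,dx$ has no residue at $\infty$. Then $y''=Py$ is solvable by Euler--Laplace integrals if and only if $P=c(x-x_0)^d$.}

The hypothesis holds for all odd $d$, and for even polynomials with $4\mid d$. In particular, $-y''+(x^2+gx^4)y=\varepsilon y$ is not solvable for any $g\neq0$ and any $\varepsilon\in\C$.

Monomial potentials are solved by Bessel functions. For the converse, note that the formal solutions at $\infty$ are $y_\pm=x^{-d/4}e^{\pm Q}(1+\cdots)$. So no solution is a polynomial times the exponential of a polynomial, and $M$ is irreducible. The Galois group is connected, since there are no finite singular points. Hence it is ${\rm SL}_2$.

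Suppose that $M\cong D\otimes\psi^*H$. Then $\psi$ is a polynomial. We may shift $a$ and $b$ by integers, and replace $(a,b)$ by $(a-b+1,2-b)$. So for Kummer's equation we can arrange ${\rm Re}\,a\geq0$, ${\rm Re}(b-a)\geq0$ and ${\rm Re}\,b\leq1$, and we put $u=e^{-\psi/2}F(\psi)$. For the other equation we can arrange $\frac12\leq{\rm Re}\,b\leq1$, and we put $u=F(\psi)$. In both cases the formal solutions $u_\pm$ at $\infty$ are exponentials times series with leading term $x^\nu$, where ${\rm Re}\,\nu\leq0$.

At a zero of $\psi$ of order $e$, the local monodromy of the functions $u$ is scalar, and their exponents are $0$ and $e(1-b)$. So $e(1-b)$ is a non-negative integer and there are no logarithms. Thus the functions $u$ are entire and have no common zero. Their Wronskian is a constant multiple of $\psi^{-b}\psi'$, which is therefore a polynomial. The twist between $M$ and the module of the $u$ then has trivial square and trivial monodromy, so it is trivial.

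Hence $u=py+qy'$ with $p,q\in k$. By (\ref{pq}), $p$ and $q$ are entire, so they are polynomials. Evaluating (\ref{pq}) on $y_\pm$ and $u_\pm$ gives $q=O(|x|^{-d/4})$, so $q=0$. Since the $u$ have no common zero, $p$ is constant. Then $\psi^{-b}\psi'$ is constant, so $\psi=c_0(x-x_0)^e$ with $e(1-b)=1$. Substitution gives
\[ P=c(x-x_0)^d+c'(x-x_0)^{d/2-1}, \]
where the second term can occur only for Kummer's equation. The condition on the residue forces $c'=0$.
\end{example}

\begin{remarks}
(1) Let $\varepsilon\neq0$. Push the equation $y''=(z^4+\varepsilon)y$ forward along $w=z^3$, and then pull it back by $w=tx^3$. The result is an object of $\F$ of rank $6$. Its fibre at $t=1$ is the sum of the three equations $y''=(x^4+\eta\varepsilon)y$ with $\eta^3=1$. They are pairwise non-isomorphic, by the argument with (\ref{pq}) in Example \ref{poly}, and the monodromy in $t$ permutes them. So the case $m=3$ of Proposition \ref{katz} does occur. The quartic oscillator is a factor of a Laplace transform of a Fuchsian system, but that system is not of Euler--Laplace type.

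(2) Theorem \ref{two} shows that an irregular second order equation which is solvable by Euler--Laplace integrals, and has no Liouvillian solutions, has a cyclic projective monodromy group. Indeed, this group is a subgroup of the projective monodromy group of an equation on $\Gm$.
\end{remarks}

\end{document}
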